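\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Path-width and random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lee and Sidiropoulos proved that the distances in an edge-weighted graph of path-width $k$ can be approximated by those in a random tree, with distortion $2^{O(k^3\log k)}$. We show that distortion $O(k)$ suffices, which is optimal up to a constant factor.

We also show that the tree can be required to be a spanning tree of the graph, at the price of increasing the distortion to $O(k\log^2k)$.
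\end{abstract}

\section{Introduction}

Graphs are finite until \ref{infinite}, and every edge $e$ has a positive length $\ell(e)$. We write $\dist_G$ for the resulting distance in $G$, and a {\em geodesic} is a shortest path between its ends. A {\em path-decomposition} of $G$ is a sequence of subsets of $V(G)$, called {\em bags}, such that:
\begin{itemize}
\item each vertex lies in a bag, and the two ends of each edge lie in a common bag; and
\item the bags containing any given vertex are consecutive.
\end{itemize}
The {\em path-width} of $G$ is the least $k$ for which all bags can be given size at most $k+1$.

A forest $T$ {\em dominates} $G$ if $V(G)\subseteq V(T)$ and $\dist_T(u,v)\ge \dist_G(u,v)$ for all $u,v\in V(G)$. A random tree $T$ dominating a connected graph $G$ has {\em distortion} at most $\alpha$ if
$$\E\dist_T(u,v)\le \alpha\dist_G(u,v)$$
for all $u,v\in V(G)$. By summing along a geodesic, we see that it is enough to have $\E\dist_T(u,v)\le\alpha\ell(uv)$ for each edge $uv$.

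For graphs with $n$ vertices, distortion $O(\log n)$ is always possible, by a theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT} that followed work of Bartal~\cite{bartal}. When can we remove the dependence on $n$? Bounding the tree-width does not help. Let $D_0$ be an edge, and obtain $D_{j+1}$ from a four-cycle by replacing each edge with a copy of $D_j$, attached by its two terminals; the new terminals are two opposite vertices of the cycle, and all edges have length one. These ``diamond graphs'' have tree-width at most two, and Gupta, Newman, Rabinovich and Sinclair~\cite{GNRS} proved:

\begin{thm}\label{lower}
There exists $c>0$ such that every random tree dominating $D_j$ has distortion at least $cj$.
\end{thm}

Bounding the path-width does help, as Lee and Sidiropoulos~\cite{LS} showed:

\begin{thm}\label{LSthm}
Every connected graph of path-width at most $k$ is dominated by a random tree with distortion $2^{O(k^3\log k)}$.
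\end{thm}

Adding the two non-terminal vertices of the four-cycle to all bags shows inductively that $D_j$ has path-width at most $2j+1$. So the best bound in \ref{LSthm} is at least linear in $k$. But what is the truth? Abraham, Filtser, Gupta and Neiman~\cite{AFGN} obtained distortion $O(\sqrt k)$ for the less demanding problem of embedding into $\ell_1$. For trees, to our knowledge, it has remained open whether the bound is even polynomial. We will prove that it is linear:

\begin{thm}\label{main}
For $k\ge1$, every connected graph of path-width at most $k$ is dominated by a random tree with distortion at most $1200k$.
\end{thm}

It is harder to make $T$ a spanning tree of $G$, with its edge lengths inherited from $G$. This problem goes back to Alon, Karp, Peleg and West~\cite{AKPW}, and Abraham and Neiman~\cite{AN} achieved distortion $O(\log n\log\log n)$. For unit lengths, Borradaile, Chambers, Eppstein, Maxwell and Nayyeri~\cite{BCEMN} found spanning trees whose average stretch is polynomial in the bandwidth or the cutwidth. Bounding either of these is more restrictive than bounding the path-width, and we know of no earlier bound in terms of path-width alone. Our second result is:

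\begin{thm}\label{spanning}
For $k\ge2$, every connected graph of path-width at most $k$ has a random spanning tree with distortion $O(k\log^2k)$.
\end{thm}

We do not know whether the factor $\log^2k$ can be removed.

The plan of both proofs loosely resembles that of a paper of Nguyen, Scott and Seymour~\cite{NSS}, on well-ordering the linear decompositions of infinite graphs. They cut a decomposition into a sequence of pieces indexed by integers, treat the pieces by an induction whose depth is controlled by the width, and concatenate. Their inductive statement prescribes how a piece meets its surroundings, and because of this the losses at different depths add up rather than multiply. In our metric setting, the inductive statements carry a deterministic bound on the distance from a vertex to the place where its piece is attached, with a constant that does not depend on $k$. The cost of separating the ends of an edge can then be estimated without using the inductive bound on distortion.

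Several tools come from elsewhere. Reducing path-width by deleting a geodesic is from~\cite{AFGN}. Random partitions at a scale proportional to the distance from a given set were used by Lee and Naor~\cite{LN}, and truncated exponential radii by Bartal~\cite{bartal}. The petals of section 3 are those of Abraham and Neiman~\cite{AN}, which refine the cones of Elkin, Emek, Spielman and Teng~\cite{EEST}.

\section{Dominating trees}

Let us say $G$ is {\em $b$-narrow} if it has a path-decomposition with all bags of size at most $b$. Thus only the null graph is $0$-narrow. Subgraphs and disjoint unions of $b$-narrow graphs are $b$-narrow. The following is well known.

\begin{thm}\label{ends}
Let $G$ be connected and $b$-narrow, with $b\ge1$. There exist $y,z\in V(G)$ such that $G\setminus V(F)$ is $(b-1)$-narrow for every connected subgraph $F$ containing $y,z$.
\end{thm}
\Proof Take $y$ in the first nonempty bag and $z$ in the last. The bags meeting a connected subgraph are consecutive, so $F$ meets every nonempty bag. This proves \ref{ends}.~\bbox

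For $s>0$, an {\em $s$-forest} for $G$ is a forest $F$ dominating $G$, such that $\dist_F(u,v)\le s$ whenever $u,v\in V(G)$ lie in the same component of $F$. The {\em cost} of an edge $uv$ of $G$ is $\dist_F(u,v)$ if $u,v$ lie in the same component, and $32s$ otherwise. For $\alpha\ge0$, we say $G$ is {\em $\alpha$-good} if for every $s>0$ there is a random $s$-forest for $G$ in which each edge $e$ has expected cost at most $\alpha\ell(e)$. A graph is $\alpha$-good if all its components are.

To {\em restrict} a dominating forest to $U\subseteq V(G)$ means to discard its components that contain no member of $U$, and to replace its remaining vertices outside $U$ by new vertices, used nowhere else.

We will alternate between trees and forests. First we concatenate forests along a geodesic to make a tree.

\begin{thm}\label{maketree}
Let $P$ be a geodesic in a connected graph $G$, such that $G\setminus V(P)$ is $\alpha$-good. For $x\in V(G)$, let $p(x)$ be a vertex of $P$ nearest to $x$, and let $h(x)=\dist_G(x,p(x))$. Then there is a random tree $T$ that includes $P$ and dominates $G$, such that:
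\begin{itemize}
\item always $\dist_T(x,p(x))\le 7h(x)$ for all $x\in V(G)$; and
\item $\E\dist_T(u,v)\le(\alpha+33)\ell(uv)$ for every edge $uv$ of $G$.
\end{itemize}
\end{thm}
\Proof Choose $\theta\in[0,1)$ uniformly. For $j\in\mathbb Z$ let $s_j=2^{j+\theta}$, and let
$$U_j=\{x\in V(G):s_j\le h(x)<2s_j\}.$$
These {\em layers} partition $V(G)\setminus V(P)$. Given $\theta$, for each nonempty layer $U_j$ take a random $s_j$-forest for $G\setminus V(P)$, as provided by $\alpha$-goodness, and let $F_j$ be its restriction to $U_j$. In each component of $F_j$ choose a vertex $z\in U_j$, and join it to $p(z)$ by an edge of length $h(z)$. Together with $P$, this makes a tree $T$. Every path of $T$ between vertices of $G$ divides, at vertices of $G$, into subpaths of $P$, joining edges, and paths of the forests $F_j$. Hence $T$ dominates $G$.

Let $x\in U_j$, and let $z$ be the vertex chosen in its component. Then $\dist_G(x,z)\le\dist_T(x,z)\le s_j$, and so $h(z)\le h(x)+s_j$. Since $P$ is a geodesic,
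$$\dist_T(x,p(x))\le s_j+h(z)+\big(h(z)+s_j+h(x)\big)\le 3h(x)+4s_j\le 7h(x).$$
This proves the first bullet.

Now let $uv$ be an edge of length $\ell$, with $h(u)\le h(v)$; thus $h(v)\le h(u)+\ell$. From the first bullet,
$$\dist_T(u,v)\le 7h(u)+\big(h(u)+\ell+h(v)\big)+7h(v)\le 16h(u)+9\ell.$$
So we may assume that $h(u)>0$. If $u,v$ lie in the same layer $U_j$, then $16h(u)\le32s_j$, and therefore $\dist_T(u,v)$ is at most $9\ell$ plus the cost of $uv$ in the $s_j$-forest. Given $\theta$, that cost has expectation at most $\alpha\ell$. The probability that $u,v$ lie in different layers is at most
$$\log_2\frac{h(v)}{h(u)}\le\frac{\ell}{h(u)\ln2}.$$
Consequently $\E\dist_T(u,v)\le 9\ell+\alpha\ell+16\ell/\ln 2\le(\alpha+33)\ell$. This proves \ref{maketree}.~\bbox

Next we cut this tree into a sequence of short pieces.

\begin{thm}\label{makeforest}
Let $P$ be a geodesic in a connected graph $G$, such that $G\setminus V(P)$ is $\alpha$-good. Then $G$ is $(\alpha+1121)$-good.
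\end{thm}
\Proof Let $s>0$ and $r=s/17$. Let $p,h,T$ be as in \ref{maketree}, and let $F$ be a random $s$-forest for $G\setminus V(P)$, as provided by $\alpha$-goodness. Choose $\sigma,\tau\in[0,r)$ uniformly and independently of $T,F$. Let $f(x)$ be the distance in $G$ from $x$ to a fixed end of $P$, and define
$$N=\{x\in V(G):h(x)\le\sigma\},\qquad N_i=\{x\in N:\tau+ir\le f(x)<\tau+(i+1)r\}\quad(i\in\mathbb Z).$$
Thus $V(P)\subseteq N$. Let $F'$ be the disjoint union of the restrictions of $T$ to the nonempty sets $N_i$, and the restriction of $F$ to $V(G)\setminus N$.

If $x,y\in N_i$, then $\dist_P(p(x),p(y))=|f(p(x))-f(p(y))|\le3r$, and so
$$\dist_T(x,y)\le7r+3r+7r=s.$$
Hence $F'$ is an $s$-forest for $G$.

Let $uv$ be an edge of length $\ell$, and condition on $\sigma,\tau$. If $u,v$ lie in the same set $N_i$, the expected cost of $uv$ is at most $(\alpha+33)\ell$. If neither lies in $N$, it is at most $\alpha\ell$. Otherwise the cost is $32s$. Since $h$ and $f$ each change by at most $\ell$ along $uv$, this last case has probability at most $2\ell/r$, and contributes at most $64s\ell/r=1088\ell$. This proves \ref{makeforest}.~\bbox

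\noindent{\bf Proof of \ref{main}.}\ \ The null graph is $0$-good. Applying \ref{makeforest} to each component, with a geodesic between the vertices $y,z$ of \ref{ends}, we deduce by induction on $b$ that every $b$-narrow graph is $1121b$-good. Now let $G$ be connected, with path-width at most $k$. By \ref{ends} it has a geodesic $P$ such that $G\setminus V(P)$ is $k$-narrow. Then \ref{maketree} gives a random dominating tree with distortion at most $1121k+33\le1200k$. This proves \ref{main}.~\bbox

Path-width was used only through \ref{ends}. So the same proof gives distortion $O(k)$ for every connected graph that can be made null in $k$ rounds, each deleting one geodesic from every remaining component. These are the graphs with a shortest path decomposition of depth $k$, in the sense of~\cite{AFGN}.

\section{Petals}

In a spanning tree we cannot join a piece directly to $P$; its connection has to run through other pieces. If each level of the induction lengthened such connections by a constant factor, the final bound would be exponential. We avoid this by giving each piece a geodesic that is kept intact, and allowing a vertex to make a detour only in proportion to how much of that geodesic it uses.

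A piece will have a prescribed root, which may lie in the middle of its path-decomposition. So we replace $P$ by a tree that reaches out from the root in both directions.

\begin{thm}\label{spine}
Let $G$ be connected and $b$-narrow, with $b\ge1$, and let $Q$ be a geodesic. There is a subtree $F$ of $G$ including $Q$, such that $G\setminus V(F)$ is $(b-1)$-narrow and $\dist_F(u,v)\le7\dist_G(u,v)$ for all $u,v\in V(F)$.
\end{thm}
\Proof Suppose that a subtree $F$ satisfies $\dist_F\le c\dist_G$, where $c\ge 1$, and add to it a shortest path from some vertex to $V(F)$, ending at $p$. For $x$ in this path and $v\in V(F)$, we have $\dist_G(x,p)\le\dist_G(x,v)$, and so $\dist_F(p,v)\le2c\dist_G(x,v)$. Hence the new tree satisfies the same inequality with $2c+1$ in place of $c$. Start with $Q$, and do this for the two vertices given by \ref{ends}. This proves \ref{spine}.~\bbox

For the rest of this section, $G$ is connected, $F$ is a subtree with $\dist_F\le7\dist_G$ on $V(F)$, and $r\in V(F)$. For $R\subseteq V(G)$ we write $\dist_R$ for $\dist_{G[R]}$. Define
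\begin{align*}
g(x)&=\min_{q\in V(F)}\big(\dist_F(r,q)/28+\dist_G(q,x)\big),\\
g^-(x)&=\max_{q\in V(F)}\big(\dist_F(r,q)/28-\dist_G(q,x)/4\big),\\
\psi(x)&=g(x)-g^-(x).
\end{align*}
With respect to $\dist_G$, the function $g$ is $1$-Lipschitz and $g^-$ is $\frac14$-Lipschitz. The function $\dist_F(r,\cdot)/28$ is $\frac14$-Lipschitz on $V(F)$, so both $g$ and $g^-$ agree with it there, and $\psi=0$ on $V(F)$. Using a vertex $q$ that attains $g(x)$, we find that $\psi(x)\ge\frac34\dist_G(x,V(F))$. We call $\psi(x)$ the {\em height} of $x$.

Each $x\notin V(F)$ has a neighbour $y$ with $g(x)=g(y)+\ell(xy)$; fix one and call it the {\em parent} of $x$. Following parents from $x$ until we reach $F$ gives a geodesic, the {\em descent} of $x$. A set $R\subseteq V(G)$ is {\em closed} if it includes $V(F)$ and contains the parent of each of its other members. In that case $G[R]$ is connected.

Let $R$ be closed, let $t\in R\setminus V(F)$, and let $D$ be the descent of $t$. For $x\in R$, define
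$$w(x)=\min_{q\in V(D)}\Big(\big(g(t)-g(q)\big)+2\big(g(q)+\dist_R(q,x)-g(x)\big)\Big).$$
Both bracketed terms are nonnegative, $w(t)=0$, and $|w(u)-w(v)|\le4\ell(uv)$ for each edge $uv$ of $G[R]$. If $0<\rho<\frac45\psi(t)$, the set $X=\{x\in R:w(x)\le\rho\}$ is the {\em petal of $R$} with {\em target} $t$ and {\em radius} $\rho$.

\begin{thm}\label{petal}
With this notation, $X$ is disjoint from $V(F)$, the graph $G[X]$ is connected, and $R\setminus X$ is closed. The vertices of $D$ in $X$ form a subpath $Q_X$ from $t$ to some vertex $c_X$. Let $o_X\in R\setminus X$ be the parent of $c_X$. For each $x\in X$ there exists $q\in V(Q_X)$ such that:
\begin{itemize}
\item $\dist_X(t,q)\le\rho$;
\item $\psi(x)\ge\psi(t)-\frac54\rho+\frac34\dist_X(q,x)$; and
\item $g(x)-g(o_X)\ge\frac12\dist_D(o_X,q)+\dist_X(q,x)$.
\end{itemize}
\end{thm}
\Proof For $q,q'\in V(D)$ we have $\dist_R(q,q')=|g(q)-g(q')|$, and it follows that $w(q)=g(t)-g(q)$. So the vertices of $D$ in $X$ form a subpath $Q_X$ starting at $t$, of length at most $\rho$.

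Let $x\in X$, let $q$ attain the minimum defining $w(x)$, and let $d=\dist_R(q,x)$. Then $g(t)-g(q)\le\rho$, so $q\in V(Q_X)$, and the first bullet holds. As $y$ moves along a geodesic of $G[R]$ from $q$ to $x$, the quantity $\dist_R(q,y)-g(y)$ does not decrease. So this geodesic lies in $X$. Hence $G[X]$ is connected and $d=\dist_X(q,x)$.

The inequality $w(x)\le\rho$ says that
\begin{equation}
2g(x)\ge\big(g(t)-\rho\big)+g(q)+2d.\tag{$*$}
\end{equation}
Thus $g(x)\ge g(t)-\rho+d$. Also $g^-(x)\le g^-(t)+(\rho+d)/4$, and the second bullet follows. In particular $\psi(x)>0$, so $X$ is disjoint from $V(F)$ and $o_X$ exists. Since $o_X\notin X$, we have $g(o_X)<g(t)-\rho$, and now $(*)$ gives the third bullet.

Finally, if $y$ is the parent of $x\in R$, then $w(x)\le w(y)$. So $R\setminus X$ is closed. This proves \ref{petal}.~\bbox

A {\em petal sequence} is a sequence $X_1,\ldots,X_n$ with union $V(G)\setminus V(F)$, such that each $X_j$ is a petal of $V(G)\setminus(X_1\cup\cdots\cup X_{j-1})$. If an edge has an end outside $F$, the first petal containing one of its ends {\em touches} the edge. It {\em cuts} the edge if it does not contain the other end.

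We will choose the sequence at random, so that the risk of cutting an edge is paid for by the drop in width in the petal that touches it. For an integer $k\ge2$, let
$$L=1+\frac12+\cdots+\frac1k,\qquad \nu=8kL,\qquad \mu=5\ln\nu,\qquad M=384L\mu.$$
Thus $M=O(\log^2k)$.

\begin{thm}\label{carve}
Let $1\le b\le k+1$, and let $G\setminus V(F)$ be $(b-1)$-narrow. There is a random petal sequence, each petal being assigned a positive integer called its {\em rank}, such that:
\begin{itemize}
\item if $X$ has rank $i$, then $i<b$ and $G[X]$ is $(b-i)$-narrow; and
\item if $e=uv$ is an edge with an end outside $F$, and $i(e)$ is the rank of the petal that touches $e$, then
$$\E\Big[\big(\psi(u)+\psi(v)\big){\bf 1}_{\{e\text{ is cut}\}}\Big]\le M\ell(e)\,\E\, i(e).$$
\end{itemize}
\end{thm}
\Proof We remove petals one at a time, and $R$ denotes the closed set of vertices that remain. The process has a {\em stage} for each $\Delta$ in a decreasing sequence of consecutive powers of two. At the start of stage $\Delta$, all vertices in $R$ have height less than $2\Delta$, and at its end they all have height less than $\Delta$. We begin with $\Delta$ large, and stop when $R=V(F)$.

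Here is stage $\Delta$. Let
$$a_i=\frac{\Delta}{8iL}\quad(1\le i\le k),\qquad \phi_i=\frac\Delta2+4(a_1+\cdots+a_i)\quad(0\le i\le k).$$
Thus $\phi_0=\Delta/2$ and $\phi_k=\Delta$. The stage has {\em rounds} $i=1,\ldots,k$. At the start of round $i$, let $G_i$ be the subgraph induced on the vertices in $R$ of height at least $\phi_{i-1}$. We will maintain that $G_i$ is $(b-i)$-narrow, meaning null if $i\ge b$. This holds for $i=1$, because $G_1$ is disjoint from $F$.

In each component $K$ of $G_i$, use \ref{ends} to choose a geodesic $P_K$ of $K$ such that $K\setminus V(P_K)$ is $(b-i-1)$-narrow. Treat these components in turn. While $P_K$ has a vertex in $R$ of height at least $\phi_i$, let $t$ be the first such vertex along $P_K$. Remove the petal of $R$ with target $t$ and radius $a_i+\xi$, and give it rank $i$. Here $\xi\in[0,a_i]$ is chosen afresh at each such {\em step}, with density
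$$\frac{\lambda\exp(-\lambda\xi)}{1-\exp(-\mu)},\qquad\text{where }\lambda=\mu/a_i.$$

\step{1}{At each step, for every radius $\rho\in[a_i,2a_i]$, the petal with target $t$ is defined and lies in $K$, and each of its vertices has distance at most $3\Delta$ from $t$ in $K$.}
We have $\psi(t)-\frac54\rho\ge\phi_{i-1}\ge\Delta/2$, so the petal is defined. By \ref{petal} it is connected and all its vertices have height at least $\phi_{i-1}$, so it lies in $K$. Since these heights are less than $2\Delta$, the first two bullets of \ref{petal} bound the distance from $t$ by $\rho+\frac43(2\Delta-\Delta/2)\le3\Delta$. This proves (1).

\bigskip

By (1), the first bullet of the theorem holds. After round $i$, every remaining vertex of height at least $\phi_i$ lies in one of the graphs $K\setminus V(P_K)$, so the invariant is maintained. After round $k$, no vertex of height at least $\Delta$ remains, since $b\le k+1$. This completes the construction.

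For the next two claims, fix a round $i$ of a stage $\Delta$, and condition on everything before it. A step {\em threatens} an edge $e=uv$ if both $u,v$ are in $R$ at that step, and $\min(w(u),w(v))\le2a_i$. Let $p_e$ be the probability that $e$ is touched in this round, and let $N_e$ be the expected number of steps of this round that threaten $e$. Let $N$ be the maximum of $N_e$ over all edges. It is finite, since each step removes its target. Put $\eta=1/(\exp(\mu)-1)\le2\nu^{-5}$.

\step{2}{The probability that an edge $e$ is cut in this round is at most $4\lambda\ell(e)(p_e+\eta N)$.}
Consider a step that threatens $e=uv$, and condition on the earlier steps. We may assume that $w(u)\le w(v)$. Let $z=\max(w(u)-a_i,0)$. The step touches $e$ exactly when $\xi\ge z$, and this has probability
$$\pi=\frac{\exp(-\lambda z)-\exp(-\mu)}{1-\exp(-\mu)}.$$
It cuts $e$ only if $z\le\xi\le z+4\ell(e)$. On this interval the density of $\xi$ is at most $\lambda(\pi+\eta)$, so the step cuts $e$ with probability at most $4\lambda\ell(e)(\pi+\eta)$. Only threatening steps can touch $e$, and at most one does. Summing over the steps and taking expectations proves (2).

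\step{3}{$\eta N\le k^{-2}$.}
Fix a vertex $u$ in a component $K$ of $G_i$. Since $P_K$ is a geodesic of $K$, its vertices within distance $3\Delta$ of $u$ in $K$ lie in a subpath $P'$ of length at most $6\Delta$. This subpath is determined at the start of the round.

Let $t,t'$ be successive targets in $P'$. Both are in $R$ when $t$ is chosen. If the subpath between them has length at most $a_i/4$ and lies in $R$ at that time, then $w(t')\le a_i$, and $t'$ is removed with $t$, which is impossible. So either this subpath is longer than $a_i/4$, or one of its edges has exactly one end in $R$ at that time. In the second case that edge was cut earlier in this round. Hence the number of targets in $P'$ is at most $1+24\Delta/a_i$ plus the number of edges of $P'$ cut in this round. Now $\Delta/a_i\le\nu$ and $\lambda\Delta\le\mu\nu$. By (2), the expected number of targets in $P'$ is therefore at most
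$$1+24\nu+24\mu\nu(1+\eta N).$$

By (1), the target of a step that threatens an edge lies in such a subpath $P'$, for one of the two ends of the edge. Consequently
$$N\le2+48\nu+48\mu\nu+48\mu\nu\eta N.$$
Since $\nu\ge12k\ge24$, we have $48\mu\nu\eta\le480\nu^{-4}\ln\nu\le1/2$. Thus $N\le200\mu\nu$, and
$$\eta N\le2000\nu^{-4}\ln\nu\le12\nu^{-2}\le k^{-2}.$$
This proves (3).

\bigskip

Now let $e=uv$ have an end outside $F$, and let $p_{\Delta,i}$ be the unconditional probability that $e$ is touched in round $i$ of stage $\Delta$. By (2) and (3), it is cut in that round with probability at most
$$\frac{32iL\mu\,\ell(e)}{\Delta}\big(p_{\Delta,i}+k^{-2}\big).$$
It can be touched in stage $\Delta$ only if $\Delta/2\le\max(\psi(u),\psi(v))<2\Delta$. This holds for at most two stages, and in each of them $\psi(u)+\psi(v)\le4\Delta$. Summing over these stages and their rounds gives
$$\E\Big[\big(\psi(u)+\psi(v)\big){\bf 1}_{\{e\text{ is cut}\}}\Big]\le128L\mu\,\ell(e)\big(\E\, i(e)+2\big)\le M\ell(e)\,\E\, i(e),$$
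because $1+\cdots+k\le k^2$ and $i(e)\ge1$. This proves \ref{carve}.~\bbox

\section{Spanning trees}

Fix $k\ge2$, let $M$ be as before, and let $\Lambda=448M+7$. The next result implies \ref{spanning}, on taking $b=k+1$ and letting $Q$ have one vertex. What makes the induction work is that the constant in its first bullet does not depend on $b$.

\begin{thm}\label{rooted}
Let $1\le b\le k+1$, let $G$ be connected and $b$-narrow, and let $Q$ be a geodesic of $G$ with an end $r$. Then $G$ has a random spanning tree $T$ such that:
\begin{itemize}
\item always $\dist_T(r,x)\le\dist_Q(r,q)+28\dist_G(q,x)$, for all $q\in V(Q)$ and $x\in V(G)$; and
\item $\E\dist_T(u,v)\le\Lambda b\,\ell(uv)$ for every edge $uv$ of $G$.
\end{itemize}
\end{thm}
\Proof We use induction on $b$. If $b=1$ then $G$ has one vertex, so let $b\ge2$. Choose $F$ by \ref{spine}, define $g,g^-,\psi$ from $F$ and $r$, and take a random petal sequence as in \ref{carve}. Given this sequence, for each petal $X$, of rank $i$ say, apply the inductive hypothesis to the $(b-i)$-narrow graph $G[X]$, with the geodesic $Q_X$ and its end $c_X$. Let $T_X$ be the resulting tree.

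Let $T$ be the union of $F$, the trees $T_X$, and the edges $c_Xo_X$. Each $o_X$ lies in $F$ or in a petal later than $X$, so $T$ is a spanning tree of $G$.

\step{1}{For each $x\in V(G)$ there exists $p\in V(F)$ such that $\dist_T(p,x)\le28\big(g(x)-g(p)\big)\le56\psi(x)$.}
If $x\in V(F)$, take $p=x$. Otherwise let $X$ be the petal containing $x$, and choose $q$ as in \ref{petal}. Let $d=\dist_X(q,x)$, and let $m$ be the length of the part of the descent of $q$ between $q$ and $o_X$. Thus $g(x)-g(o_X)\ge m/2+d$. By the inductive hypothesis,
$$\dist_T(o_X,x)\le m+28d\le28\big(g(x)-g(o_X)\big).$$
Also
$$g^-(x)-g^-(o_X)\le(m+d)/4\le\big(g(x)-g(o_X)\big)/2,$$
and so $g(x)-g(o_X)\le2\big(\psi(x)-\psi(o_X)\big)$. Repeat this with $o_X$ in place of $x$ until we reach a vertex $p$ of $F$, and add the inequalities. Since $\psi(p)=0$, this proves (1).

\bigskip

With $x,p$ as in (1), we have $\dist_T(r,p)=28g(p)$. Hence for each $q\in V(Q)$,
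$$\dist_T(r,x)\le28g(x)\le\dist_Q(r,q)+28\dist_G(q,x),$$
from the definition of $g$. This proves the first bullet.

\step{2}{For every edge $uv$, $\dist_T(u,v)\le448\big(\psi(u)+\psi(v)\big)+7\ell(uv)$.}
Let $p,p'$ be given by (1) for $u,v$, and let $s=56(\psi(u)+\psi(v))$. Then $\dist_T(u,p)+\dist_T(v,p')\le s$, and so $\dist_G(p,p')\le s+\ell(uv)$. Hence $\dist_F(p,p')\le7s+7\ell(uv)$. This proves (2).

\bigskip

Let $e=uv$ be an edge. If both its ends are in $F$, the second bullet follows from (2), so we assume they are not. Condition on the petal sequence. If $e$ is cut, we use (2). If not, both its ends lie in a petal of rank $i(e)$, and the inductive hypothesis bounds the expectation of $\dist_T(u,v)$ by $\Lambda(b-i(e))\ell(e)$. Since always $1\le i(e)<b$, it follows from \ref{carve} that
$$\frac{\E\dist_T(u,v)}{\ell(e)}\le7+448M\,\E\, i(e)+\Lambda\big(b-\E\, i(e)\big)\le\Lambda b.$$
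This proves \ref{rooted}.~\bbox

Since the bound does not involve the number of vertices, it passes to infinite graphs. The {\em line-width} of a graph is defined like path-width, but with the bags indexed by an arbitrary linearly ordered set (see~\cite{NSS}).

\begin{thm}\label{infinite}
For $k\ge2$, every connected locally finite graph with unit edge lengths and line-width at most $k$ has a random spanning tree with distortion $O(k\log^2k)$.
\end{thm}
\Proof Write the graph $G$ as an increasing union of finite connected subgraphs. Each has path-width at most $k$, and so has a random spanning tree as in \ref{rooted}. The space of subsets of $E(G)$ is compact and metrizable, so a subsequence of these trees converges in distribution to a random subgraph $T$. Almost surely $T$ has no cycle.

For an edge $uv$ and an integer $m\ge0$, the event $\dist_T(u,v)>m$ depends on only finitely many edges, so its probability is the limit of the corresponding probabilities for the finite trees. Summing over $m$ and using Fatou's lemma, we obtain $\E\dist_T(u,v)\le\Lambda(k+1)$. In particular, $T$ is almost surely connected and spanning. This proves \ref{infinite}.~\bbox

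\end{document}
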